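\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\OO{{\mathcal O}}
\newcommand\Pico{\operatorname{Pic^0}}
\newcommand\Alb{\operatorname{Alb}}
\newcommand\coker{\operatorname{coker}}
\newcommand\pihat{\widehat{\pi}_1}

\theoremstyle{plain}
\newtheorem*{introdeff}{Definition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{termnot}[thm]{Terminology/Notation}
\newtheorem{hyp}[thm]{Hypothesis}

\begin{document}

\title[Irregular varieties with large fundamental group]
{On the Euler characteristic of irregular varieties with large fundamental group}
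\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar conjectured that a variety of general type and maximal Albanese
dimension satisfies $\chi(\omega_X)>0$, and Ein and Lazarsfeld gave a
counterexample. We prove that the conjecture is true, in every dimension, for
varieties with large algebraic fundamental group, for instance for aspherical
varieties with residually finite fundamental group. For the same class we prove
Kotschick's conjecture: such a variety fibres over the circle if and only if it
has a holomorphic one-form without zeros. The proof locates the zeros of a very
general one-form in the canonical base locus of every finite \'etale cover.
\end{abstract}

\maketitle
\setlength{\parskip}{.1in}

\section{Introduction}

The holomorphic Euler characteristic is the simplest invariant through which the
fundamental group of a projective variety influences its canonical bundle. Let
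$X$ be a smooth complex projective variety of \emph{maximal Albanese dimension},
that is, with a generically finite map to a subvariety of an abelian variety. By
the generic vanishing theorem of Green and Lazarsfeld (\cite{gl1}) one has
$$\chi(\omega_X)\ge 0,$$
and equality holds if $X$ is not of general type. Koll\'ar conjectured that,
conversely, the inequality is strict when $X$ is of general type
(\cite[17.9]{shaf}). This is true in dimension at most two, but Ein and
Lazarsfeld found a threefold for which it fails (\cite[Ex. 1.13]{el}). Their
threefold contains projective planes, so part of its geometry is invisible to
the fundamental group. The following notion excludes this phenomenon.

\begin{introdeff}[Koll\'ar, {\cite[Ch. 4]{shaf}}]
A normal projective variety $X$ has large algebraic fundamental group if, for
every subvariety $Z\subseteq X$ of positive dimension with normalization
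$Z^\nu$, the image of $\pi_1(Z^\nu)$ in the profinite completion $\pihat(X)$ of
$\pi_1(X)$ is infinite.
\end{introdeff}

A subvariety which is not contracted by the Albanese map always satisfies this
condition. So the condition concerns only the Albanese fibres, and these can
satisfy it only thanks to the non-abelian part of $\pi_1(X)$. The question studied
here is: \emph{does Koll\'ar's conjecture hold for varieties with large
fundamental group?}

Let us recall what is known. Chen, Debarre and Jiang (\cite{cdj}) showed that
the Albanese variety of a counterexample to Koll\'ar's conjecture has at least
three simple factors, and they classified the counterexamples of dimension
three. Further structure theorems are due to Chen and Jiang (\cite{cj}). These
results are birational, whereas largeness is not. A smooth variety with large
fundamental group has no rational curves, hence it is minimal, and in dimension
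three the answer is positive by Miyaoka's inequality (\cite{miyaoka}). This
argument does not extend to dimension four. In arbitrary dimension Gromov proved
that $\chi(\omega_X)>0$ for K\"ahler hyperbolic manifolds (\cite{gromov}), a
class which contains no variety with abelian fundamental group. The
$L^2$-vanishing theorems of Jost--Zuo (\cite{jz}) and Deng--Wang (\cite{dw})
apply to other large classes of varieties, but a vanishing theorem gives only
the weak inequality.

A second problem turns out to be closely related. A holomorphic one-form without
zeros makes $X$ a $C^\infty$ fibre bundle over the circle (\cite{tischler}), and
Kotschick conjectured the converse (\cite{kotschick}). This has been studied for
surfaces by Schreieder (\cite{schreieder}), for threefolds by Hao and Schreieder
(\cite{hs}), and for varieties with simple Albanese variety by Dutta, Hao and Liu
(\cite{dhl}). Our main result settles both problems for the varieties at hand,
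with no restriction on the dimension or on $\Alb X$.

\begin{thmalpha}\label{A}
Let $X$ be a smooth complex projective variety of maximal Albanese dimension,
with large algebraic fundamental group. The following are equivalent:\\
(a) $X$ is of general type;\\
(b) $\chi(\omega_X)>0$;\\
(c) $X$ is not a $C^\infty$ fibre bundle over the circle;\\
(d) every holomorphic one-form on $X$ has a zero.
\end{thmalpha}

The new implication is $(d)\Rightarrow(b)$. The implication $(a)\Rightarrow(d)$
is a theorem of Popa and Schnell (\cite{ps}). As a special case we get

\begin{coralpha}\label{B}
Let $X$ be a smooth projective variety of general type, having a finite \'etale
cover of maximal Albanese dimension. Assume that $\pi_1(X)$ is residually finite
and that the universal cover of $X$ has no compact analytic subsets of positive
dimension (for example, that it is contractible or Stein). Then
$\chi(\omega_X)>0$.
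\end{coralpha}

Theorem \ref{A} comes from a pointwise statement, which makes no assumption on
the fundamental group. We call a holomorphic one-form on an abelian variety
\emph{irrational} if its restriction to every non-zero abelian subvariety is
non-zero. Abelian subvarieties being countable, a very general one-form is
irrational.

\begin{thmalpha}\label{C}
Let $X$ be a smooth projective variety of maximal Albanese dimension with
$\chi(\omega_X)=0$, and let $\theta$ be the pull-back of an irrational one-form
on $\Alb X$. Then every zero of $\theta$ lies on a subvariety $Z$ of positive
dimension such that $\pi_1(Z^\nu)$ has finite image in $\pihat(X)$.
\end{thmalpha}

The implication $(a)\Rightarrow(b)$ of Theorem \ref{A} holds also when $X$ has
Gorenstein canonical singularities (Corollary \ref{singular}). In this form
neither hypothesis can be removed. Indeed the Ein--Lazarsfeld threefold has a
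smooth model, whose fundamental group is not large, and a model with large
algebraic fundamental group, whose singularities are terminal of index two.

Two natural extensions are not reached by our argument. Since it uses finite
covers, we cannot drop residual finiteness from Corollary \ref{B}. Nor do we know
whether $\chi(\omega_X)>0$ for all Gorenstein minimal varieties of general type
and maximal Albanese dimension.

The proof is short, and it does not use the classification results quoted above.
It compares two properties of the canonical base loci of the finite \'etale
covers of $X$. The results needed from the literature are stated in \S2.

In \S3 we prove that if $\omega_X\otimes\alpha$ has no sections for general
$\alpha\in\Pico X$, then the zeros of an irrational one-form are base points of
$\omega_X$, even relatively to the Albanese map. The method is to conjugate the
derivative complex of Green and Lazarsfeld, as was done for other purposes in
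\cite{gl1,gl2,el}.

In \S4 we show that, when the algebraic fundamental group is large, any given
relative base point disappears on a suitable finite \'etale cover. The use of
covers to increase the positivity of adjoint bundles goes back to Koll\'ar
(\cite{shaf}); see also \cite{dd}, and \cite{dl} for abelian covers. What makes
it applicable to the canonical bundle itself is that the trivial line bundle is
nef and big relative to a generically finite map.

The vanishing of $\chi$ passes to finite \'etale covers, so the two statements
can be played against each other. This is done in \S5. The Appendix contains a
lemma on the degrees of subvarieties in covers.

We work over $\CC$. Varieties and subvarieties are irreducible and projective,
and the varieties denoted $X$, $Y$, $A$ have positive dimension. A morphism is
called generically finite if it is generically finite onto its image.

\section{Generic vanishing, one-forms and adjoint bundles}

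\subsection{Generic vanishing}

\begin{termnot}
Let $a:X\rightarrow A$ be a morphism from a normal variety to an abelian
variety. We write
$$V^0_a(\omega_X)=\{\alpha\in\Pico A\ |\ h^0(\omega_X\otimes a^*\alpha)>0\}.$$
This is a Zariski closed subset of $\Pico A$. We say that $\omega_X$ is
\emph{$a$-generated at} $x\in X$ if the map
$a^*a_*\omega_X\rightarrow\omega_X$ is surjective at $x$.
\end{termnot}

\begin{thm}[{\cite{gl1}, \cite[Rem. 1.6]{el}}]\label{GV}
Let $Y$ be smooth and let $b:Y\rightarrow A$ be a generically finite morphism to
an abelian variety. Then $h^0(\omega_Y\otimes b^*\alpha)=\chi(\omega_Y)$ for
general $\alpha\in\Pico A$. In particular $\chi(\omega_Y)\ge 0$, with equality
if and only if $V^0_b(\omega_Y)\ne\Pico A$.
\end{thm}

Let $\exp:H^1(\OO_Y)\rightarrow\Pico Y$ be the exponential map. Near the origin,
the higher direct images of the Poincar\'e bundle are the cohomology sheaves of
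the derivative complex. In top degree, where base change holds, this reads as
follows.

\begin{thm}[{\cite[Thm. 3.2]{gl2}}]\label{derivative}
Let $Y$ be smooth of dimension $n$. For all $v$ in a neighbourhood of $0$ in
$H^1(\OO_Y)$,
$$h^n(Y,\exp v)=\dim\coker\bigl(v\,\cup:H^{n-1}(\OO_Y)\rightarrow
H^n(\OO_Y)\bigr).$$
\end{thm}

For generically finite maps, the next result follows from the decomposition
theorem of Chen and Jiang (\cite{cj}) together with a result of Debarre on
$M$-regular sheaves (\cite{debarre}).

\begin{thm}[{\cite[Thm. B]{lps}}]\label{isogeny}
Let $Y$ be smooth and let $b:Y\rightarrow A$ be a morphism to an abelian
variety. There is an isogeny $\mu:A'\rightarrow A$ such that
$\mu^*b_*\omega_Y$ is globally generated.
\end{thm}

\subsection{One-forms and vector fields}

\begin{thm}[{\cite{ps}}]\label{PS}
On a smooth variety of general type every holomorphic one-form has a zero.
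\end{thm}

\begin{termnot}\label{resolution}
For a normal variety $X$ we denote by $\rho:\widetilde X\rightarrow X$ its
functorial resolution. It is an isomorphism over the smooth locus, and it commutes
with \'etale base change. Moreover, for every open set $U\subseteq X$, a vector
field on the smooth locus of $U$ extends to a regular vector field on
$\rho^{-1}(U)$ (\cite[Cor. 4.7]{gkk}). If $X$ has canonical, hence rational,
singularities, then $R\rho_*\omega_{\widetilde X}=\omega_X$. In that case $X$
and $\widetilde X$ have the same canonical forms, the same $\chi$ and the same
loci $V^0$. We say that $X$ is of general type if $\widetilde X$ is.

Given $a:X\rightarrow A$ and a one-form $\theta$ on $A$, we put
$\widetilde\theta=(a\circ\rho)^*\theta$.
\end{termnot}

\subsection{Sections of adjoint bundles}
We will use Koll\'ar's singular version of the theorem of Angehrn and Siu
(\cite{as}).

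\begin{thm}[{\cite[Thm. 5.8]{pairs}}]\label{AS}
Let $(Y,\Delta)$ be a projective klt pair of dimension $n$, and let $M$ be a line
bundle with $M\equiv K_Y+\Delta+N$, where $N$ is a nef and big $\QQ$-Cartier
$\QQ$-divisor. Let $y\in Y$ be a point such that
$$N^{\dim W}\cdot W>\binom{n+1}{2}^{\dim W}$$
for every subvariety $W$ of positive dimension containing $y$. Then $M$ has a
section which does not vanish at $y$.
\end{thm}

\section{Zeros of one-forms are base points}

In this section the morphism to the abelian variety need not be generically
finite.

\begin{hyp}\label{hyp}
$X$ is an $n$-dimensional variety with Gorenstein canonical singularities,
$a:X\rightarrow A$ is a morphism to an abelian variety such that
$V^0_a(\omega_X)\ne\Pico A$, and $\theta$ is an irrational one-form on $A$.
\end{hyp}

\subsection{Global base points}

\begin{lem}\label{division}
Under Hypothesis \ref{hyp} the map
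$$\widetilde\theta\,\wedge:H^0(\Omega^{n-1}_{\widetilde X})\rightarrow
H^0(\omega_{\widetilde X})$$
is surjective.
\end{lem}

\begin{proof}
Put $b=a\circ\rho$, let $v\in H^1(\OO_A)$ be the class of $\bar\theta$, and
suppose that the map is not surjective. By Hodge symmetry, neither is
$$b^*v\,\cup:H^{n-1}(\OO_{\widetilde X})\rightarrow H^n(\OO_{\widetilde X}).$$
By Theorem \ref{derivative} we have $H^n(\widetilde X,b^*\exp(tv))\ne0$ for all
small $t\in\CC$. By Serre duality this means that
$\exp(-tv)\in V^0_a(\omega_X)$. Since $V^0_a(\omega_X)$ is Zariski closed, the
same holds for all $t\in\CC$. Thus $V^0_a(\omega_X)$ contains the Zariski closure
$T$ of the connected subgroup $\exp(\CC v)$.

Now $T$ is an abelian subvariety of $\Pico A$, so $T=\Pico(A/B)$ for an abelian
subvariety $B\subseteq A$. Its Lie algebra $H^1(\OO_{A/B})$ contains $v$.
Conjugating, $\theta$ is pulled back from $A/B$, and so it restricts to zero on
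$B$. As $\theta$ is irrational, $B=0$. Hence $V^0_a(\omega_X)=\Pico A$, against
the hypothesis.
\end{proof}

\begin{prop}\label{global}
Assume Hypothesis \ref{hyp}. If $x\in X$ is not a base point of $|\omega_X|$,
then $\widetilde\theta$ has no zeros on $\rho^{-1}(x)$.
\end{prop}

\begin{proof}
Let $s\in H^0(\omega_X)=H^0(\omega_{\widetilde X})$ generate the line bundle
$\omega_X$ on an open neighbourhood $U$ of $x$. By Lemma \ref{division} we can
write $s=\widetilde\theta\wedge\eta$, with $\eta$ a holomorphic $(n-1)$-form. If
$x$ is a smooth point this already proves the statement.

In general, contraction with $s$ identifies the tangent bundle of the smooth
locus of $U$ with its bundle of $(n-1)$-forms. So on that locus there is a vector
field $\xi$ with $\iota_\xi s=\eta$, and
$$s=\widetilde\theta\wedge\iota_\xi s=\widetilde\theta(\xi)\,s .$$
Therefore $\widetilde\theta(\xi)=1$. By \ref{resolution}, $\xi$ extends to a
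regular vector field on $\rho^{-1}(U)$, where the identity
$\widetilde\theta(\xi)=1$ still holds. So $\widetilde\theta$ vanishes nowhere on
$\rho^{-1}(U)$.
\end{proof}

\subsection{Relative base points}
In the last proposition, sections which are defined only locally over $A$ are
enough.

\begin{thm}\label{relative}
Assume Hypothesis \ref{hyp}. If $\omega_X$ is $a$-generated at $x\in X$, then
$\widetilde\theta$ has no zeros on $\rho^{-1}(x)$.
\end{thm}

\begin{proof}
Theorem \ref{isogeny}, applied to $\widetilde X$, gives an isogeny
$\mu:A'\rightarrow A$ such that $\mu^*a_*\omega_X$ is globally generated. By
flat base change this sheaf is the direct image on $A'$ of the canonical bundle
of $X\times_AA'$, and it generates that bundle at the points above $x$. Choose
such a point $x'$. Let $X'$ be the connected component of $X\times_AA'$
containing it, and let $a':X'\rightarrow A'$ be the projection. Then $x'$ is not
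a base point of $|\omega_{X'}|$.

The triple $(X',a',\mu^*\theta)$ satisfies Hypothesis \ref{hyp}. Indeed
$\mu^*\theta$ is irrational, and for $\alpha\in\Pico A$ we have
$$h^0(\omega_{X'}\otimes a'^*\mu^*\alpha)\le
\sum_{\beta\in\ker(\mu^*:\Pico A\rightarrow\Pico A')}
h^0\bigl(\omega_X\otimes a^*(\alpha\otimes\beta)\bigr),$$
which is zero for general $\alpha$. By Proposition \ref{global}, the pull-back
of $\widetilde\theta$ to $\widetilde{X'}=\widetilde X\times_XX'$ has no zeros
above $x'$. The map $\widetilde{X'}\rightarrow\widetilde X$ is \'etale and sends
the fibre above $x'$ onto $\rho^{-1}(x)$. The statement follows.
\end{proof}

Combined with Theorem \ref{PS}, this gives a non-vanishing result for varieties
of arbitrary Albanese dimension.

\begin{cor}\label{free}
Let $X$ be a variety of general type with Gorenstein canonical singularities, and
let $a:X\rightarrow A$ be a morphism to an abelian variety. Assume that
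$\omega_X$ is $a$-generated at every point (for example, that $|\omega_X|$ is
base point free). Then $H^0(\omega_X\otimes a^*\alpha)\ne0$ for all
$\alpha\in\Pico A$.
\end{cor}

\section{Removing base points on finite covers}

\begin{termnot}
For a normal variety $X$, let $S(X)$ be the union of the subvarieties $Z$ of
positive dimension such that $\pi_1(Z^\nu)$ has finite image in $\pihat(X)$.
Thus $X$ has large algebraic fundamental group if and only if
$S(X)=\emptyset$.
\end{termnot}

\begin{thm}\label{generation}
Let $X$ be a variety with Gorenstein canonical singularities, let
$a:X\rightarrow A$ be a generically finite morphism to an abelian variety, and
let $x\notin S(X)$. Then there is a connected finite \'etale cover
$g:Y\rightarrow X$ such that $\omega_Y$ is $(a\circ g)$-generated at all points
above $x$.
\end{thm}

\begin{proof}
Let $n=\dim X$, and let $L$ be an ample divisor on $A$. Then $a^*L$ is nef and
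big. By Kodaira's lemma there is an effective Cartier divisor $E$ such that
$$N:=a^*L-\delta E$$
is ample for all small rational $\delta>0$. As $X$ is klt, we can fix such a
$\delta$ so that $(X,\delta E)$ is klt. Let $m$ be a positive integer such that
$mN$ is Cartier.

We apply Lemma \ref{degrees} of the Appendix with $H=mN$ and
$C=\bigl(m\binom{n+1}{2}\bigr)^n$. This gives a connected finite \'etale cover
$g:Y\rightarrow X$ such that, for every subvariety $W$ of dimension $k>0$ meeting
$g^{-1}(x)$,
$$(g^*N)^k\cdot W>\frac{C}{m^k}\ge\binom{n+1}{2}^k .$$
Put $b=a\circ g$. Since $g$ is \'etale, the pair $(Y,\delta g^*E)$ is klt and
$\omega_Y$ is a line bundle. Moreover
$$K_Y+b^*L\equiv K_Y+\delta g^*E+g^*N .$$
By Theorem \ref{AS}, for each $y\in g^{-1}(x)$ the line bundle $\omega_Y(b^*L)$
has a section which does not vanish at $y$. Trivializing $\OO_A(L)$ near $b(y)$,
we obtain a local section of $b_*\omega_Y$ which generates $\omega_Y$ at $y$.
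\end{proof}

\section{Proof of the Theorems}

\subsection{Location of the zeros}
Theorem \ref{C} is the case of the following statement where $X$ is smooth and
$a$ is the Albanese map.

\begin{thm}\label{zeros}
Let $X$ be a variety with Gorenstein canonical singularities and
$\chi(\omega_X)=0$. Let $a:X\rightarrow A$ be a generically finite morphism to
an abelian variety, and let $\theta$ be an irrational one-form on $A$. Then all
zeros of $\widetilde\theta$ lie in $\rho^{-1}(S(X))$.
\end{thm}

\begin{proof}
Let $x\notin S(X)$. Let $g:Y\rightarrow X$ be the cover given by Theorem
\ref{generation}, put $b=a\circ g$, and choose $y\in g^{-1}(x)$. The resolution
$\widetilde Y=\widetilde X\times_XY$ is an \'etale cover of $\widetilde X$, hence
$$\chi(\omega_{\widetilde Y})=\deg g\cdot\chi(\omega_{\widetilde X})=0 .$$
Since $b$ is generically finite, Theorem \ref{GV} yields
$V^0_b(\omega_Y)\ne\Pico A$. So $(Y,b,\theta)$ satisfies Hypothesis \ref{hyp}. As
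$\omega_Y$ is $b$-generated at $y$, Theorem \ref{relative} shows that the
pull-back of $\widetilde\theta$ to $\widetilde Y$ has no zeros above $y$.
Therefore $\widetilde\theta$ has no zeros on $\rho^{-1}(x)$.
\end{proof}

\begin{cor}\label{singular}
Let $X$ be a variety of general type with Gorenstein canonical singularities and
large algebraic fundamental group. If $X$ has a generically finite morphism to an
abelian variety, then $\chi(\omega_X)>0$.
\end{cor}

\begin{proof}
Otherwise $\chi(\omega_X)=0$, by Theorem \ref{GV}. Then Theorem \ref{zeros}
produces a one-form without zeros on $\widetilde X$, contradicting Theorem
\ref{PS}.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
\ \\
$(a)\Rightarrow(d)$ is Theorem \ref{PS}.

\noindent $(d)\Rightarrow(b)$. If $(b)$ fails, then $\chi(\omega_X)=0$ by Theorem
\ref{GV}. Since $S(X)=\emptyset$, Theorem \ref{zeros} shows that the pull-back of
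an irrational one-form on $\Alb X$ has no zeros.

\noindent $(b)\Rightarrow(a)$. By Theorem \ref{GV},
$h^0(\omega_X\otimes\alpha)>0$ for all $\alpha\in\Pico X$. On a variety of
maximal Albanese dimension, a line bundle with this property is big (see
\cite[Prop. 3.2]{bps}).

\noindent $(b)\Rightarrow(c)$. We recall the standard argument. Suppose that
$p:X\rightarrow S^1$ is a fibre bundle with fibre $F$. Let $\mathcal L$ be the
pull-back of the rank one local system on $S^1$ with monodromy $\lambda$, where
$|\lambda|=1$ and neither $\lambda$ nor $\lambda^{-1}$ is an eigenvalue of the
monodromy of $p$ on $H^*(F,\CC)$. By the Wang sequence, $H^*(X,\mathcal L)=0$. The
line bundle $\alpha=\mathcal L\otimes_\CC\OO_X$ lies in $\Pico X$, and the Hodge
decomposition for unitary local systems gives $H^i(\omega_X\otimes\alpha)=0$ for
all $i$. Hence $\chi(\omega_X)=0$.

\noindent $(c)\Rightarrow(d)$. The real part of a holomorphic one-form without
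zeros is a closed real one-form without zeros. By Tischler's theorem
(\cite{tischler}), a closed manifold carrying such a form fibres over the
circle.\qed

\subsection{Proof of Corollary \ref{B}}
The hypotheses and the sign of $\chi$ are preserved by finite \'etale covers, so
we can assume that $X$ has maximal Albanese dimension. Let $Z$ be a subvariety of
positive dimension. If $\pi_1(Z^\nu)$ had finite image in $\pi_1(X)$, a finite
\'etale cover of $Z^\nu$ would map to the universal cover of $X$, with image a
compact analytic set of positive dimension. So the image of $\pi_1(Z^\nu)$ is
infinite, and by residual finiteness it injects into $\pihat(X)$. Thus Theorem
\ref{A} applies.

Finally, a Stein manifold has no compact analytic subsets of positive dimension.
Neither does a contractible K\"ahler manifold, because its K\"ahler form is
exact.\qed

\subsection{Examples}

\begin{exa}[The Ein--Lazarsfeld threefold, {\cite[Ex. 1.13]{el}}]
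For $i=1,2,3$ let $C_i\rightarrow E_i$ be a ramified double cover of an elliptic
curve. Let $V$ be the quotient of $C_1\times C_2\times C_3$ by the diagonal
involution. Then $V$ is of general type and $\chi(\omega_V)=0$. It is finite over
$E_1\times E_2\times E_3$, so its algebraic fundamental group is large. Its
singularities are of type $\frac12(1,1,1)$. Hence the Gorenstein hypothesis is
needed in Corollary \ref{singular}.

Let $X$ be the blow-up of $V$ at the singular points. Then $X$ is smooth, and
$S(X)$ is the union of the exceptional planes. Let $\theta=\sum t_i\,dz_i$ with
all $t_i\ne0$, where $z_i$ is a flat coordinate on $E_i$. On the product of the
curves, $\theta$ vanishes exactly at the fixed points of the involution. Near one
of these we can write $z_i=x_i^2$. In the chart $u=x_1^2$, $y_2=x_2/x_1$,
$y_3=x_3/x_1$ of $X$ we have
$$\theta=d\bigl(u\,(t_1+t_2y_2^2+t_3y_3^2)\bigr).$$
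So the zero locus of $\theta$ on $X$ consists of one conic in each exceptional
plane, in agreement with Theorem \ref{C}.
\end{exa}

\begin{exa}
The hypotheses of Theorem \ref{A} do not force the Albanese map to become finite
on some finite cover. Let $M$ be a compact quotient of an irreducible bounded
symmetric domain of rank at least two by a torsion-free lattice. Then $M$ has
large algebraic fundamental group, and all its finite \'etale covers have
irregularity zero. Let $\Gamma\subset M$ be a smooth curve, and let $A$ be an
abelian variety of dimension $n\ge3$. Let $X\subset A\times M$ be the intersection
of $\dim M$ general, sufficiently ample divisors containing $\{0\}\times\Gamma$.

Then $X$ is a smooth $n$-fold, generically finite over $A$, and
$\pi_1(X)=\pi_1(A)\times\pi_1(M)$ by the Lefschetz theorem. So $X$ has large
algebraic fundamental group. On the other hand, the Albanese map of every finite
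\'etale cover of $X$ contracts the curves lying above $\{0\}\times\Gamma$.
\end{exa}

\section{Appendix: degrees of subvarieties in finite covers}

The lemma below is a pointwise form of a known principle (see \cite{shaf}, and
\cite{dd} for smooth varieties with large algebraic fundamental group). We
include the proof, since we need it at a prescribed point of a possibly singular
variety.

\begin{lem}\label{degrees}
Let $X$ be a normal variety, $H$ an ample Cartier divisor, $x\notin S(X)$ a point
and $C$ a positive integer. There is a connected finite \'etale Galois cover
$g:Y\rightarrow X$ such that
$$(g^*H)^{\dim W}\cdot W>C$$
for every subvariety $W\subseteq Y$ of positive dimension which meets
$g^{-1}(x)$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the set of subvarieties $Z\subseteq X$ of positive dimension
such that $x\in Z$ and $H^{\dim Z}\cdot Z\le C$. For $Z\in\mathcal S$, let
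$\Pi_Z\subseteq\pi_1(X)$ be the image of $\pi_1(Z^\nu)$. It is well defined up to
conjugation.

\noindent{\bf Claim.} \emph{The subgroups $\Pi_Z$, for $Z\in\mathcal S$, fall
into finitely many conjugacy classes.}

By the theory of Chow varieties, the members of $\mathcal S$ are the fibres of
finitely many families $\mathcal Z\subseteq X\times T$, with $\mathcal Z$ and $T$
integral of finite type. Consider the normalization $\mathcal Z^\nu\rightarrow T$
of one of them. There is a dense Zariski open subset $T^\circ\subseteq T$ over
which the fibres of $\mathcal Z^\nu$ are the normalizations of those of
$\mathcal Z$, and over which $\mathcal Z^\nu$ is a topologically locally trivial
fibration (\cite[Cor. 5.1]{verdier}). As $T^\circ$ is connected, the conjugacy
class of $\Pi_{\mathcal Z_t}$ does not depend on $t\in T^\circ$. The Claim follows
by noetherian induction on $T$.

Since $x\notin S(X)$, each $\Pi_Z$ has infinite image in $\pihat(X)$. So it has an
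image of order greater than $C$ in some finite quotient of $\pi_1(X)$. By the
Claim, a single finite quotient $G$ has this property for all $Z\in\mathcal S$.
Let $g:Y\rightarrow X$ be the corresponding Galois cover.

Let $W$ be as in the statement, and put $k=\dim W$ and $Z=g(W)$. Then $x\in Z$,
and
\begin{equation}\label{projection}
(g^*H)^k\cdot W=\deg(W\rightarrow Z)\,(H^k\cdot Z).
\end{equation}
Both factors on the right of (\ref{projection}) are positive integers. If
$Z\notin\mathcal S$, the second one exceeds $C$. If $Z\in\mathcal S$, the first
one does. Indeed $W^\nu$ is a connected component of $Z^\nu\times_XY$, so its
degree over $Z^\nu$ is the order of the image of $\Pi_Z$ in $G$.
\end{proof}

\begin{thebibliography}{GKK}

\bibitem[AS]{as} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point
separation for adjoint bundles}, Invent. Math. \textbf{122} (1995).

\bibitem[BPS]{bps} M.A. Barja, R. Pardini and L. Stoppino, \emph{Linear systems
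on irregular varieties}, J. Inst. Math. Jussieu \textbf{19} (2020);
arXiv:1606.03290.

\bibitem[CDJ]{cdj} J.A. Chen, O. Debarre and Z. Jiang, \emph{Varieties with
vanishing holomorphic Euler characteristic}, J. Reine Angew. Math. \textbf{691}
(2014).

\bibitem[CJ]{cj} J.A. Chen and Z. Jiang, \emph{Positivity in varieties of maximal
Albanese dimension}, J. Reine Angew. Math. \textbf{736} (2018).

\bibitem[De]{debarre} O. Debarre, \emph{On coverings of simple abelian
varieties}, Bull. Soc. Math. France \textbf{134} (2006).

\bibitem[DW]{dw} Y. Deng and B. Wang, \emph{$L^2$-vanishing theorem and a
conjecture of Koll\'ar}, preprint (2024).

\bibitem[DD]{dd} G. Di Cerbo and L.F. Di Cerbo, \emph{On Seshadri constants of
varieties with large fundamental group}, Ann. Sc. Norm. Super. Pisa Cl. Sci.
\textbf{19} (2019).

\bibitem[DL]{dl} L.F. Di Cerbo and L. Lombardi, \emph{Moving Seshadri constants,
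and coverings of varieties of maximal Albanese dimension}, Asian J. Math.
\textbf{25} (2021).

\bibitem[DHL]{dhl} Y. Dutta, F. Hao and Y. Liu, \emph{Generic vanishing, 1-forms,
and topology of Albanese maps}, Math. Z. \textbf{306} (2024).

\bibitem[EL]{el} L. Ein and R. Lazarsfeld, \emph{Singularities of theta divisors
and the birational geometry of irregular varieties}, J. Amer. Math. Soc.
\textbf{10} (1997).

\bibitem[GKK]{gkk} D. Greb, S. Kebekus and S. Kov\'acs, \emph{Extension theorems
for differential forms and Bogomolov--Sommese vanishing on log canonical
varieties}, Compos. Math. \textbf{146} (2010).

\bibitem[GL1]{gl1} M. Green and R. Lazarsfeld, \emph{Deformation theory, generic
vanishing theorems, and some conjectures of Enriques, Catanese and Beauville},
Invent. Math. \textbf{90} (1987).

\bibitem[GL2]{gl2} M. Green and R. Lazarsfeld, \emph{Higher obstructions to
deforming cohomology groups of line bundles}, J. Amer. Math. Soc. \textbf{4}
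(1991).

\bibitem[Gr]{gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge
theory}, J. Differential Geom. \textbf{33} (1991).

\bibitem[HS]{hs} F. Hao and S. Schreieder, \emph{Holomorphic one-forms without
zeros on threefolds}, Geom. Topol. \textbf{25} (2021).

\bibitem[JZ]{jz} J. Jost and K. Zuo, \emph{Vanishing theorems for
$L^2$-cohomology on infinite coverings of compact K\"ahler manifolds and
applications in algebraic geometry}, Comm. Anal. Geom. \textbf{8} (2000).

\bibitem[K1]{shaf} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms},
Princeton University Press, 1995.

\bibitem[K2]{pairs} J. Koll\'ar, \emph{Singularities of pairs}, in Algebraic
geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 1, Amer.
Math. Soc., 1997.

\bibitem[Ko]{kotschick} D. Kotschick, \emph{Holomorphic one-forms, fibrations
over the circle, and characteristic numbers of K\"ahler manifolds}, Math. Proc.
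Cambridge Philos. Soc. \textbf{172} (2022).

\bibitem[LPS]{lps} L. Lombardi, M. Popa and C. Schnell, \emph{Pushforwards of
pluricanonical bundles under morphisms to abelian varieties}, J. Eur. Math. Soc.
\textbf{22} (2020).

\bibitem[Mi]{miyaoka} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension
of a minimal variety}, in Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math.
\textbf{10}, 1987.

\bibitem[PS]{ps} M. Popa and C. Schnell, \emph{Kodaira dimension and zeros of
holomorphic one-forms}, Ann. of Math. \textbf{179} (2014).

\bibitem[Sc]{schreieder} S. Schreieder, \emph{Zeros of holomorphic one-forms and
topology of K\"ahler manifolds}, Int. Math. Res. Not. (2021).

\bibitem[Ti]{tischler} D. Tischler, \emph{On fibering certain foliated manifolds
over $S^1$}, Topology \textbf{9} (1970).

\bibitem[Ve]{verdier} J.-L. Verdier, \emph{Stratifications de Whitney et
th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976).

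\end{thebibliography}

\end{document}
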